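\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\mideal}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title[Stacked manifolds and the weak Lefschetz property]{On stacked manifolds and the weak Lefschetz property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Murai and Nevo showed that, for an orientable homology $(d-1)$-manifold whose vertex links have the weak Lefschetz property, the $\tilde g$-vector is an $M$-vector and detects $(r-1)$-stackedness for $r<\frac d2$. We remove the orientability assumption, prove their conjecture on socles, and settle the remaining case $r=\frac d2$. For triangulated manifolds, these results are unconditional in characteristics $0$ and $2$. We also disprove, in every characteristic other than $2$, the conjecture that all homology spheres have the weak Lefschetz property. In odd characteristic it fails for triangulations of the $6$-sphere.
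\end{abstract}

\maketitle

\section{Introduction}

A triangulated $d$-manifold with boundary is \emph{$r$-stacked} if all its faces of dimension at most $d-r-1$ lie in the boundary. The generalized lower bound theorem, conjectured by McMullen and Walkup \cite{MW} and completed in \cite{MN1}, says that for $r\leq \frac d2$ a simplicial $d$-polytope has an $(r-1)$-stacked triangulation exactly when $g_r=0$. In this paper we study the analogous statement for manifolds, together with the Lefschetz property on which it rests.

Let $\kk$ be an infinite field. For a simplicial complex $\Delta$, we write $\beta_i(\Delta)=\dim_\kk\widetilde H_i(\Delta;\kk)$, and we denote the star and the link of a face $F$ by
$$\st_\Delta(F)=\{G: F\cup G\in\Delta\},\qquad \lk_\Delta(F)=\{G\in\st_\Delta(F):F\cap G=\emptyset\}.$$
We call $\Delta$ a \emph{($\kk$-)homology $d$-manifold without boundary} if the link of each nonempty face $F$ has the $\kk$-homology of $S^{d-\#F}$, and a \emph{homology $d$-sphere} if this also holds for $F=\emptyset$. In a \emph{homology $d$-manifold with boundary} $\Sigma$, links may also be acyclic, and the faces with acyclic links, together with $\emptyset$, must form a homology $(d-1)$-manifold without boundary $\partial\Sigma$. Stackedness of $\Sigma$ is defined as above. A homology manifold without boundary is \emph{$r$-stacked} if it equals $\partial\Sigma$ for some $r$-stacked $\Sigma$.

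Let $\Delta$ have dimension $d-1$, and let $f_i$ be the number of its $i$-faces. Its $h$-numbers are given by $\sum_i h_it^i=\sum_i f_{i-1}t^i(1-t)^{d-i}$. Put $g_j=h_j-h_{j-1}$, where $h_{-1}=h_{d+1}=0$, and
$$b_j=\sum_{i=1}^j(-1)^{j-i}\beta_{i-1},\qquad \tilde g_j=g_j-\binom{d+1}{j}b_j.$$
The vector $\tilde g(\Delta)=(\tilde g_0,\dots,\tilde g_{\lfloor d/2\rfloor})$ was introduced by Murai and Nevo \cite{MN2}, following a conjecture of Bagchi and Datta \cite{BD}. Suppose that $\Delta$ is a connected orientable homology manifold without boundary, and that its vertex links have the weak Lefschetz property (WLP, see Section 2). Novik and Swartz \cite{NS2} proved that $\tilde g(\Delta)$ is non-negative. Murai and Nevo \cite[Theorem 5.4 and Corollary 5.8]{MN2} proved that it is an \emph{$M$-vector}, that is, the Hilbert function of a standard graded algebra. They also proved, for $r<\frac d2$, that $\tilde g_r=0$ if and only if $\Delta$ is $(r-1)$-stacked.

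Murai and Novik \cite{MNo} later removed orientability from the non-negativity and from the case of equality with $r<\frac d2$. The case $r=\frac d2$ is harder, since there the stackedness of the links is not determined by their face numbers and does not imply that of $\Delta$. It was known for $r=2$ \cite{Ba,Mu} and for Bagchi's locally tame manifolds \cite{Ba}.

Our results are the following. In (a) and (b), $\Delta$ is a connected homology $(d-1)$-manifold without boundary, orientable or not, whose vertex links have the WLP.

\begin{itemize}
\item[(a)] \emph{Socles and $M$-vectors:} For $r\leq\frac d2$, the quotient of the Stanley--Reisner ring of $\Delta$ by $d+1$ generic linear forms has a socle of dimension at least $\binom{d+1}r\beta_{r-1}$ in degree $r$ (Theorem \ref{socle}). This proves \cite[Conjecture 5.9]{MN2}. It follows that $\tilde g(\Delta)$ is an $M$-vector and satisfies inequalities stronger than Macaulay's.
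\item[(b)] \emph{Enumerative criterion in the whole range:} For every $1\leq r\leq\frac d2$, one has $\tilde g_r=0$ if and only if $\Delta$ is $(r-1)$-stacked (Theorem \ref{stacked}).
\item[(c)] \emph{Failure of the WLP:} For every odd prime $p$, some triangulation of $S^6$ fails the WLP in characteristic $p$. Also, for $k\geq3$ and $\chr\kk\neq2$, every $k$-dimensional complex is contained in a $\kk$-homology $2k$-sphere (Theorems \ref{odd} and \ref{universal}). Hence all $\kk$-homology spheres have the WLP if and only if $\chr\kk=2$ (Corollary \ref{iff}).
\end{itemize}

By the work of Papadakis and Petrotou \cite{PP} (see also \cite{APP,KX}), the assumption on links is automatic in characteristic $2$. For triangulated manifolds it is automatic in characteristic $0$ as well. In these cases (b) gives a complete answer to \cite[Question 5.10]{MN2}.

The examples in (c) contradict two statements in the literature. One is \cite[Theorem I]{APP} in characteristics other than $2$. The other is the extension of the results of \cite{Ad} to all rational homology spheres (see \cite[Remark 1.1]{Ad}). The examples do not conflict with the theorems in characteristic $2$, with the Lefschetz theorem for triangulated spheres in characteristic $0$, or with the $g$-theorem for triangulated spheres. They show that Theorem \ref{socle} needs an assumption on links whenever $\chr\kk\ne2$. We do not know whether its numerical consequences need one (Question \ref{q1}).

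Section 2 compares Koszul homology with simplicial cohomology. Section 3 contains the proofs of (a) and (b), and Section 4 contains the constructions in (c).

\section{Koszul homology of Stanley--Reisner rings}

Let $S=\kk[x_1,\dots,x_n]$ and $\mideal=(x_1,\dots,x_n)$. The Stanley--Reisner ring of a simplicial complex $\Gamma$ on $[n]$ is $\kk[\Gamma]=S/I_\Gamma$, where $I_\Gamma$ is generated by the monomials $x_F=\prod_{v\in F}x_v$ with $F\notin\Gamma$. A minimal non-face with $j+1$ vertices is a \emph{missing $j$-face}, and $m_j(\Gamma)$ denotes the number of these. We refer to \cite{BH} for commutative algebra.

A homology $(d-1)$-sphere $\Gamma$ has the \emph{WLP} if there are a linear system of parameters (l.s.o.p.) $\Theta$ and a linear form $w$ such that, for $A=\kk[\Gamma]/(\Theta)$, the map $\times w:A_{j-1}\to A_j$ is injective for $j\leq\frac{d+1}2$ and surjective for $j\geq\frac{d+1}2$. Generic $\Theta$ and $w$ then have the same property. The next result is due to Papadakis and Petrotou \cite{PP}. In this form it follows from \cite[Theorems 1.2 and 1.3]{KX} by specializing the indeterminates.

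\begin{lemma}\label{PP}
An $\FF_2$-homology sphere is a homology sphere with the WLP over every infinite field of characteristic $2$ or $0$.
\end{lemma}

For a subspace $E\subset S_1$ and a graded $S$-module $M$, let $K(E;M)=\bigwedge E\otimes M$ be the Koszul complex, graded by $K_i(E;M)_j=\bigwedge^iE\otimes M_{j-i}$. Its differential is $\sum_v\iota_v\otimes x_v$, where $\iota_v$ is the contraction with the functional `coefficient of $x_v$'. We write $H_i(E;M)$ for its homology, and we abbreviate $\kk[\Gamma]$ to $\Gamma$ in this notation. We use four standard facts.
\begin{itemize}
\item[(K1)] If $E'=E\oplus\kk y$, then there is an exact sequence
$$H_i(E;M)_{j-1}\xrightarrow{\pm y}H_i(E;M)_j\to H_i(E';M)_j\xrightarrow{\pi}H_{i-1}(E;M)_{j-1},$$
where $\pi$ sends the class of $y\wedge a+a'$, with $a,a'\in K(E;M)$, to that of $a$.
\item[(K2)] $\dim_\kk H_1(S_1;\Gamma)_{j}=m_{j-1}(\Gamma)$.
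\item[(K3)] If $\dim\Gamma=d-1$ and $\dim_\kk E=d+1$, then $\sum_i(-1)^i\dim_\kk H_i(E;\Gamma)_j=g_j(\Gamma)$.
\item[(K4)] Let $\Gamma$ be Cohen--Macaulay, let $E$ have a basis $\Theta,w$ with $\Theta$ an l.s.o.p., and let $A=\kk[\Gamma]/(\Theta)$. Then $H_1(E;\Gamma)\cong(0:_Aw)(-1)$, and $H_i(E;\Gamma)=0$ for $i\geq2$.
\end{itemize}

\subsection*{A comparison map}
Let $C^\bullet(\Gamma)$ be the exterior algebra on $e_1,\dots,e_n$ modulo the monomials $e_F$ with $F\notin\Gamma$. With the differential $\delta=(e_1+\dots+e_n)\wedge-$, this is the augmented cochain complex, so $H^q(C^\bullet(\Gamma))=\widetilde H^{q-1}(\Gamma;\kk)$. Let $U(E;\Gamma)$ be the complex with $U_i(E;\Gamma)_j=\bigwedge^jE\otimes C^{j-i}(\Gamma)$ for $i\in\ZZ$ and differential $1\otimes\delta$. Define $\psi:U(E;\Gamma)\to K(E;\Gamma)$ by
$$\psi(\xi\otimes e_{v_1}\wedge\dots\wedge e_{v_q})=\iota_{v_1}\cdots\iota_{v_q}\xi\otimes x_{v_1}\cdots x_{v_q}.$$
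The $\iota_v$ anticommute and have square zero, so $\psi$ is a well-defined chain map. It commutes with restriction to subcomplexes and with inclusions $E\subset E'$. We denote the induced maps by
$$\textstyle\psi_{i,j}:\bigwedge^jE\otimes\widetilde H^{j-i-1}(\Gamma;\kk)\longrightarrow H_i(E;\Gamma)_j.$$
They give an explicit form of the relation between cohomology and socles that Novik and Swartz \cite{NS1} found when $E$ is spanned by an l.s.o.p.

\begin{lemma}\label{killed}
The image of $\psi_{i,j}$ is annihilated by $\mideal$.
\end{lemma}

\begin{proof}
Let $c$ be a cocycle and $v$ a vertex of $\Gamma$. As $\st_\Gamma(v)$ is acyclic, we may change $c$ by a coboundary so that it involves only faces $F\notin\st_\Gamma(v)$. For these faces $x_vx_F=0$ in $\kk[\Gamma]$. Hence $x_v\psi(\xi\otimes c)=0$.
\end{proof}

\begin{lemma}\label{enlarge}
If $\psi_{0,j}$ and $\psi_{1,j+1}$ are surjective, then
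$$\dim_\kk H_1(E;\Gamma)_{j+2}\leq m_{j+1}(\Gamma).$$
\end{lemma}

\begin{proof}
Let $E'=E\oplus\kk y$. By Lemma \ref{killed}, $y$ annihilates $H_1(E;\Gamma)_{j+1}$. So $H_1(E;\Gamma)_{j+2}\to H_1(E';\Gamma)_{j+2}$ is injective by (K1). It is now enough to show that $E'$ satisfies the assumption, since we can then enlarge $E$ step by step to $S_1$ and apply (K2).

For $\psi_{0,j}$ this holds because $H_0(E';\Gamma)$ is a quotient of $H_0(E;\Gamma)$. Let $z\in H_1(E';\Gamma)_{j+1}$. By assumption $\pi(z)=\psi_{0,j}(\sum_l\xi_l\otimes c_l)$ with $\xi_l\in\bigwedge^jE$ and $c_l\in\widetilde H^{j-1}(\Gamma;\kk)$. The class
$$z'=(-1)^j\psi_{1,j+1}\Big(\sum_l(y\wedge\xi_l)\otimes c_l\Big)$$
satisfies $\pi(z')=\pi(z)$. Thus $z-z'$ comes from $H_1(E;\Gamma)_{j+1}$, and so it also lies in the image of $\psi_{1,j+1}$.
\end{proof}

The resolution by stars in the next proof is the partition complex of \cite{Ad,AY}.

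\begin{proposition}\label{compare}
Let $\Delta$ be a homology $(d-1)$-manifold without boundary, and let $E$ be spanned by $d+1$ generic linear forms.
\begin{itemize}
\item[(i)] $\psi_{i,j}$ is bijective for $i\geq2$ and injective for $i=1$.
\item[(ii)] If the vertex links of $\Delta$ have the WLP and $j\leq\frac d2$, then $\psi_{1,j}$ is bijective and $\psi_{0,j}$ is injective.
\end{itemize}
\end{proposition}

\begin{proof}
For $\Gamma\subset\Delta$, consider the subcomplexes $K^+(\Gamma)=\bigwedge E\otimes\mideal\kk[\Gamma]$ and $U^+(\Gamma)=\bigwedge E\otimes C^{\geq1}(\Gamma)$. Let $Q(\Gamma)$ be the mapping cone of $\psi:U^+(\Gamma)\to K^+(\Gamma)$. The map induced by $\psi$ on the quotients is the identity of $\bigwedge E$. So $Q(\Gamma)$ is quasi-isomorphic to the cone of $\psi$ itself, and we have exact sequences
\begin{align}\label{cone}
H_{i+1}(Q(\Gamma))\to H_i(U(E;\Gamma))\xrightarrow{\psi}H_i(E;\Gamma)\to H_i(Q(\Gamma)).
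\end{align}
Put $Q^p=\bigoplus_{G\in\Delta,\,\#G=p}Q(\st_\Delta(G))$. The restriction maps, with the signs of the simplicial coboundary, give a sequence of complexes
\begin{align}\label{partition}
0\to Q(\Delta)=Q^0\to Q^1\to\dots\to Q^d\to0.
\end{align}
This sequence is exact. Indeed, the corresponding sequences for $K^+$ and $U^+$ split according to monomials. A monomial with support $F\neq\emptyset$ survives in $\st_\Delta(G)$ if and only if $G\in\st_\Delta(F)$. Its summand is therefore $\bigwedge E\otimes C^\bullet(\st_\Delta(F))$, which is exact.

For $G\neq\emptyset$, the star of $G$ is acyclic and Cohen--Macaulay of dimension $d-1$. Hence $H_i(Q(\st_\Delta(G)))\cong H_i(E;\st_\Delta(G))$, and this vanishes for $i\geq2$ by (K4). Let $Z^p$ be the kernel of $Q^p\to Q^{p+1}$. By \eqref{partition} there are exact sequences
$$H_{i+1}(Z^{p+1})\to H_i(Z^p)\to H_i(Q^p).$$
Descending induction on $p$ gives $H_i(Z^p)=0$ for $i\geq2$ and $p\geq1$. As $Z^1\cong Q(\Delta)$, part (i) follows from \eqref{cone}. We also obtain an injection
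$$H_1(Q(\Delta))_j\hookrightarrow\bigoplus_vH_1(E;\st_\Delta(v))_j.$$
Eliminating $x_v$ identifies a generic Artinian reduction of $\kk[\st_\Delta(v)]$ with one of $\kk[\lk_\Delta(v)]$. Thus, under the assumptions of (ii), the right-hand side vanishes by (K4). Now (ii) follows from \eqref{cone}.
\end{proof}

For $\Delta$ and $E$ as in the proposition, part (i) and (K3) give
\begin{align}\label{euler}
\dim_\kk H_0(E;\Delta)_j-\dim_\kk H_1(E;\Delta)_j=g_j-\binom{d+1}jb_{j-2},
\end{align}
where $b_i=0$ for $i\leq0$. Note also that $b_j+b_{j-1}=\beta_{j-1}$.

\section{The $\tilde g$-vector and stacked manifolds}

Throughout this section, $\Delta$ is a connected homology $(d-1)$-manifold without boundary. We do not assume that it is orientable.

\subsection*{Socles and $M$-vectors}
We write $\Soc(R)=(0:_R\mideal)$. We denote by $a^{\langle r\rangle}$ Macaulay's upper bound for $\dim_\kk R_{r+1}$ when $R$ is a standard graded algebra with $\dim_\kk R_r=a$.

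\begin{theorem}\label{socle}
Suppose that the vertex links of $\Delta$ have the WLP. Let $E$ be spanned by $d+1$ generic linear forms, and let $R'=\kk[\Delta]/(E)$. Then, for $1\leq r\leq\frac d2$,
$$\dim_\kk R'_r=\tilde g_r+\binom{d+1}r\beta_{r-1}\quad\text{and}\quad\dim_\kk\Soc(R')_r\geq\binom{d+1}r\beta_{r-1}.$$
Moreover, $\tilde g(\Delta)$ is an $M$-vector, and
$$\tilde g_{r+1}+\binom{d+1}{r+1}\beta_r\leq\tilde g_r^{\langle r\rangle}\qquad\text{for }1\leq r\leq\tfrac d2-1.$$
\end{theorem}

\begin{proof}
We have $R'=H_0(E;\Delta)$. By Proposition \ref{compare}(ii) and \eqref{euler},
$$\dim_\kk R'_r=g_r+\binom{d+1}r(\beta_{r-2}-b_{r-2})=\tilde g_r+\binom{d+1}r\beta_{r-1}.$$
The subspace $J_r=\im\psi_{0,r}$ of $R'_r$ has dimension $\binom{d+1}r\beta_{r-1}$ by Proposition \ref{compare}(ii), and it lies in the socle by Lemma \ref{killed}. In particular, it is an ideal. The Hilbert function of $R'/\bigoplus_{r\leq d/2}J_r$ begins with $\tilde g(\Delta)$. The last inequality is Macaulay's theorem for $R'/J_r$.
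\end{proof}

\subsection*{Stacked spheres of even dimension}
For a simplicial complex $\Gamma$, let $\Gamma(j)$ be the complex of all sets whose subsets of cardinality at most $j+1$ belong to $\Gamma$. Its ideal is generated by the elements of $I_\Gamma$ of degree at most $j+1$.

The inequality in the next proposition is known (see \cite{Na,MNZ}), and a similar criterion for stackedness below the middle degree is \cite[Corollary 1.4]{MNZ}. For the case of equality we follow the strategy of \cite{MN1}, first proving Cohen--Macaulayness and then computing the canonical module.

\begin{proposition}\label{sphere}
Let $L$ be a homology $(2r-2)$-sphere with the WLP. Then $m_r(L)\leq g_{r-1}(L)$. If equality holds, then $D=L(r-1)$ is an acyclic homology $(2r-1)$-manifold with $\partial D=L$.
\end{proposition}

\begin{proof}
Let $E$ be spanned by a generic l.s.o.p.\ $\Theta$ of $\kk[L]$ and a generic linear form $w$, and let $A=\kk[L]/(\Theta)$. The WLP and (K4) give $H_0(E;L)_j=0$ for $j\geq r$ and $H_1(E;L)_j=0$ for $j\leq r$. With the Dehn--Sommerville relations, they also give
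$$\dim_\kk H_1(E;L)_{r+1}=h_r(L)-h_{r+1}(L)=g_{r-1}(L).$$
Consider the exact sequence
\begin{align}\label{NDL}
0\to N\to\kk[D]\to\kk[L]\to0.
\end{align}
Here $N_j=0$ for $j\leq r$ and $\dim_\kk N_{r+1}=m_r(L)$. Thus $D$ and $L$ have the same Koszul homology in degrees at most $r$. In particular $H_0(E;D)_r=0$, so $H_0(E;D)=A/wA$. In degree $r+1$ we get the exact sequence
$$0\to H_1(E;D)_{r+1}\to H_1(E;L)_{r+1}\to N_{r+1}\to0,$$
which proves the inequality.

Suppose that equality holds. Then $H_1(E;D)_j=0$ for $j\leq r+1$. For $j\geq r$ we have $H_0(E;D)_j=0$ and $m_{j+1}(D)=0$. So, by Lemma \ref{enlarge}, $H_1(E;D)_{j+1}=0$ implies $H_1(E;D)_{j+2}=0$. Hence $H_1(E;D)=0$. A basis of $E$ is therefore a regular sequence on $\kk[D]$, and $\kk[D]$ is Cohen--Macaulay of Krull dimension $2r$.

The long exact sequence of \eqref{NDL} now gives $H_1(E;N)=0$ and $N/EN\cong(0:_Aw)(-1)$. Thus $N$ is a maximal Cohen--Macaulay $\kk[D]$-module. The module $N/EN$ has the same length as $A/wA$, and its socle is one-dimensional because $A$ is Gorenstein.

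Let $\omega$ be the $\ZZ^n$-graded canonical module of $\kk[D]$, and put $N^\dagger=\Hom_{\kk[D]}(N,\omega)$. Then $N^\dagger$ is maximal Cohen--Macaulay, and $N^\dagger/EN^\dagger$ is the Matlis dual of $N/EN$ up to a shift \cite[\S3.3]{BH}. So $N^\dagger$ is cyclic, and a surjection $\kk[D]\to N^\dagger$ is bijective modulo $E$. Since a basis of $E$ is a regular sequence on $N^\dagger$, this surjection is an isomorphism.

Applying $\Hom_{\kk[D]}(-,\omega)$ to \eqref{NDL}, we obtain a $\ZZ^n$-graded exact sequence
$$0\to\omega\to N^\dagger\to\omega_{\kk[L]}\to0.$$
As $L$ is a homology sphere, $\omega_{\kk[L]}\cong\kk[L]$ with no shift. Hence the generator of $N^\dagger$ has degree $0\in\ZZ^n$, and $\omega\cong N$ as $\ZZ^n$-graded modules. By Hochster's formula \cite[Theorem 5.3.8]{BH}, for $F\in D$ the component of $\omega$ in the degree of $x_F$ has dimension $\beta_{2r-1-\#F}(\lk_D(F))$. This number is thus $0$ for $F\in L$ and $1$ for $F\notin L$. All other Betti numbers of links vanish because $D$ is Cohen--Macaulay.
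\end{proof}

\subsection*{Enumerative criterion}

\begin{theorem}\label{stacked}
Suppose that the vertex links of $\Delta$ have the WLP, and let $1\leq r\leq\frac d2$. Then $\Delta$ is $(r-1)$-stacked if and only if $\tilde g_r(\Delta)=0$.
\end{theorem}

\begin{proof}
Every $(r-1)$-stacked homology $(d-1)$-manifold without boundary with $r\leq\frac d2$ has $\tilde g_r=0$, by \cite[Theorem 3.1 and Proposition 5.2]{MN2}. Conversely, let $\tilde g_r=0$, and let $E$ be as in Theorem \ref{socle}. The proof of that theorem shows that $\psi_{0,r}$ is surjective.

First let $r<\frac d2$. The surjection $H_0(E;\Delta)_r\to H_0(E;\st_\Delta(v))_r$ kills $\im\psi_{0,r}$, since the star is acyclic. So its target, which has dimension $g_r(\lk_\Delta(v))$, is zero. For $r<\frac d2$, a homology $(d-2)$-sphere with the WLP and $g_r=0$ is $(r-1)$-stacked \cite{MN1}. In the same range, $\Delta$ is $(r-1)$-stacked if all its vertex links are \cite[Theorem 4.6]{MN2}. This settles the case $r<\frac d2$.

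Now let $d=2r$. We count the missing $(r+1)$-faces of $\Delta$. By Lemma \ref{killed}, $H_0(E;\Delta)_j=0$ for $j\geq r+1$. As $\Delta$ has odd dimension, Klee's relations \cite{Kl} give $h_i=h_{d-i}$. So $g_{r+1}=-g_r$ and $g_{r+2}=-g_{r-1}$. Also $g_r=\binom{d+1}rb_r=\binom{d+1}{r+1}b_r$. Hence \eqref{euler} yields
\begin{align*}
\dim_\kk H_1(E;\Delta)_{r+1}&=g_r+\binom{d+1}{r+1}b_{r-1}=\binom{d+1}{r+1}\beta_{r-1},\\
\dim_\kk H_1(E;\Delta)_{r+2}&=g_{r-1}+\binom{d+1}{r+2}b_r=g_{r-1}+\frac r{r+2}g_r.
\end{align*}
By the first equation, the injective map $\psi_{1,r+1}$ is bijective. So Lemma \ref{enlarge} applies with $j=r$, and the second equation gives
\begin{align}\label{lower}
(r+2)m_{r+1}(\Delta)\geq rg_r+(r+2)g_{r-1}.
\end{align}
On the other hand, if $F$ is a missing $(r+1)$-face of $\Delta$ and $v\in F$, then $F\setminus\{v\}$ is a missing $r$-face of $\lk_\Delta(v)$. By Proposition \ref{sphere},
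\begin{align}\label{upper}
(r+2)m_{r+1}(\Delta)&\leq\sum_vm_r(\lk_\Delta(v))\\
\nonumber&\leq\sum_vg_{r-1}(\lk_\Delta(v))=rg_r+(r+2)g_{r-1}.
\end{align}
The last step follows from McMullen's identity $\sum_vh_i(\lk_\Delta(v))=(i+1)h_{i+1}+(d-i)h_i$ \cite{Mc}, which holds for all pure complexes.

By \eqref{lower}, both inequalities in \eqref{upper} are equalities. The first equality shows that every missing $r$-face of a vertex link is a face of $\Delta$. The second shows that $D_v=\lk_\Delta(v)(r-1)$ is an acyclic homology $(d-1)$-manifold with boundary $\lk_\Delta(v)$, for every vertex $v$.

Put $\Sigma=\Delta(r)$. As in \cite{Ba}, we finish by showing that $\lk_\Sigma(v)=D_v$. A set $G$ with $v\notin G$ lies in $\lk_\Sigma(v)$ if and only if $G\in D_v$ and every $(r+1)$-subset of $G$ lies in $\Delta$. The second condition follows from the first, because such a subset is then a face or a missing face of $\lk_\Delta(v)$. Thus $\lk_\Sigma(v)=D_v$.

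For $v\in F\in\Sigma$ we now have $\lk_\Sigma(F)=\lk_{D_v}(F\setminus\{v\})$. This link is acyclic if $F\in\Delta$, and it has the homology of $S^{d-\#F}$ otherwise. So $\Sigma$ is a homology $d$-manifold with $\partial\Sigma=\Delta$. Its faces of dimension at most $r=d-r$ lie in $\Delta$, so it is $(r-1)$-stacked.
\end{proof}

Lemma \ref{PP} gives the following unconditional statement.

\begin{corollary}\label{uncond}
The conclusions of Theorems \ref{socle} and \ref{stacked} hold for every connected $\FF_2$-homology manifold without boundary when $\chr\kk$ is $0$ or $2$. In particular, in these characteristics they hold for all triangulations of closed connected manifolds.
\end{corollary}

\section{Spheres without the weak Lefschetz property}

If a homology $2k$-sphere has the WLP, then each of its subcomplexes $\Gamma$ satisfies
\begin{align}\label{nostress}
\big(\kk[\Gamma]/(\theta_1,\dots,\theta_{2k+2})\big)_{k+1}=0
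\end{align}
for generic linear forms $\theta_i$. This fails for the $k$-skeleton of the $(2k+2)$-simplex, whose Stanley--Reisner ring agrees up to degree $k+1$ with a polynomial ring in $2k+3$ variables. The resulting link between the WLP and embeddability goes back to Kalai and Sarkaria (see \cite[\S1]{Ad}). We use it to prove the following two theorems.

\begin{theorem}\label{odd}
For every odd prime $p$ and every $k\geq3$, there is a triangulation of $S^{2k}$ which fails the WLP over every infinite field of characteristic $p$.
\end{theorem}

\begin{theorem}\label{universal}
Let $k\geq3$. Every $k$-dimensional simplicial complex is a subcomplex of a complex which is a homology $2k$-sphere over all fields of characteristic other than $2$. In particular, some such sphere fails the WLP over all infinite fields of characteristic other than $2$.
\end{theorem}

Both proofs rest on the fact that van Kampen's embedding obstruction has order at most $2$. Its insensitivity to odd torsion was exploited in another context by Avramidi, Okun and Schreve \cite{AOS}.

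\subsection*{The van Kampen obstruction}
Let $\Gamma$ have dimension $k$. Let $\Gamma^*$ be the union of the cells $\sigma\times\tau$ over all pairs of disjoint faces, on which $\ZZ/2$ acts by exchanging the factors, and let $\overline\Gamma$ be the quotient. The \emph{van Kampen obstruction} $o(\Gamma)\in H^{2k}(\overline\Gamma;\ZZ)$ is the pullback of the generator of $H^{2k}(\RR P^\infty;\ZZ)=\ZZ/2$ under the map classifying the double cover $\Gamma^*\to\overline\Gamma$. In particular $2o(\Gamma)=0$. For any general position map $f:|\Gamma|\to\RR^{2k}$ that is linear on faces, $o(\Gamma)$ is represented by the cocycle of intersection numbers $f\sigma\cdot f\tau$. See \cite{Me} for these facts.

\begin{lemma}\label{embed}
If $k\geq3$ and $o(\Gamma)=0$, then $\Gamma$ is a subcomplex of a triangulation of $S^{2k}$.
\end{lemma}

\begin{proof}
By the theorem of van Kampen, Shapiro and Wu (see \cite{FKT,Me}), the assumptions imply that $\Gamma$ has a PL embedding in $\RR^{2k}$. By \cite[Theorem 2]{AP}, a finite complex with a PL embedding in a PL manifold is a subcomplex of some triangulation of that manifold.
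\end{proof}

\subsection*{Triangulated spheres in odd characteristic}

\begin{proof}[Proof of Theorem \ref{odd}]
Let $X$ be a polyhedron obtained by attaching a $k$-cell to $S^{k-1}$ by a map of degree $p$. Embed $X$ in $\RR^{2k+1}$ in general position, let $W$ be a regular neighborhood, and let $T$ be a PL triangulation of the closed orientable $2k$-manifold $\partial W$. Let $\Gamma$ be the $k$-skeleton of $T$. By Lemma \ref{embed}, it suffices to show that $\Gamma$ violates \eqref{nostress} when $\chr\kk=p$, and that $o(\Gamma)=0$.

Over any field, Lefschetz duality gives $H_i(W,\partial W)\cong H^{2k+1-i}(X)$. As $X$ is $\FF_2$-acyclic, $T$ is an $\FF_2$-homology sphere. Hence $g_{k+1}(T)=0$ by the Dehn--Sommerville relations. Over $\kk$ we get $\widetilde H_i(T)\cong\widetilde H_i(X)$ for $i\leq k-1$. So $\beta_{k-1}(T)=1$, and $\beta_i(T)=0$ for $i<k-1$. Let $E$ be spanned by $2k+2$ generic linear forms. By \eqref{euler} and Proposition \ref{compare}(i),
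$$\dim_\kk H_0(E;T)_{k+1}=\dim_\kk H_1(E;T)_{k+1}\geq\binom{2k+2}{k+1}.$$
The rings $\kk[T]$ and $\kk[\Gamma]$ agree up to degree $k+1$, so $\Gamma$ violates \eqref{nostress}.

Remove from $|T|$ an interior point of a facet. The resulting manifold $M$ is $\FF_2$-acyclic and contains $|\Gamma|$. Let $Y$ be the complement of the diagonal in $M\times M$, and let $\overline Y$ be its quotient by the exchange of factors. The Thom isomorphism $H_i(M\times M,Y)\cong H_{i-2k}(M)$ shows that $Y$ has finitely generated integral homology, and that $H^i(Y;\FF_2)=0$ for $i\geq2k$. By the Gysin sequence of the double cover, $H^i(\overline Y;\FF_2)$ injects into $H^{i+1}(\overline Y;\FF_2)$ for all $i\geq2k$. Since $\overline Y$ has finite dimension, $H^{2k}(\overline Y;\FF_2)=0$.

It follows that multiplication by $2$ is surjective on $H^{2k}(\overline Y;\ZZ)$. This group is finitely generated, by the Cartan--Leray spectral sequence, so it is finite of odd order. Thus the generator of $H^{2k}(\RR P^\infty;\ZZ)$ pulls back to zero on $\overline Y$. Restricting to $\overline\Gamma\subset\overline Y$ gives $o(\Gamma)=0$.
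\end{proof}

\subsection*{Homology spheres with prescribed subcomplexes}
We use the Vietoris--Begle theorem: a proper surjection of locally compact polyhedra whose fibers are acyclic over a coefficient ring induces an isomorphism in cohomology with those coefficients. The next lemma is a simplicial form of Wilder's monotone mapping theorem \cite{Wi}. The subdivision in its proof is the one used in \cite{AP}.

\begin{lemma}\label{collapse}
Let $\Gamma'$ be a subcomplex of a triangulation $X$ of $S^m$, and let $\phi:\Gamma'\to\Gamma$ be a simplicial surjection such that $\phi^{-1}(y)$ is $\ZZ[\frac12]$-acyclic for all $y\in|\Gamma|$. Then $\Gamma$ is a subcomplex of a complex $\Delta$ which is a $\kk$-homology $m$-sphere whenever $\chr\kk\neq2$.
\end{lemma}

\begin{proof}
Subdivide $X$ stellarly at all faces not in $\Gamma'$, in order of decreasing dimension. A face of the result consists of a face $\tau\in\Gamma'$ and the barycenters of a chain $F_1\subsetneq\dots\subsetneq F_l$ of faces outside $\Gamma'$ that contain $\tau$. Thus $\Gamma'$ becomes an induced subcomplex. Do this a second time, and call the result $X$ again. Let $\rho$ be a nonempty face with no vertex in $\Gamma'$. Then the faces $\tau\in\Gamma'$ with $\tau\cup\rho\in X$ are the subsets of a single face $\tau_\rho$, namely the set of vertices of $F_1$ lying in $\Gamma'$.

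Extend $\phi$ by the identity on the vertices outside $\Gamma'$, taken to be distinct from those of $\Gamma$. Let $\Delta=\{\phi(F):F\in X\}$. For $y\in|\Delta|$, let $\rho$ be the set of vertices outside $\Gamma$ in the support of $y$. If $\rho=\emptyset$, then $\phi^{-1}(y)$ is a fiber of the original map. Otherwise it is a fiber of an affine map on the simplex $\rho\cup\tau_\rho$, hence convex.

So all fibers are $\kk$-acyclic, and $\Delta$ has the $\kk$-cohomology of $S^m$. Applying the Vietoris--Begle theorem also over $|\Delta|\setminus\{y\}$, and then duality in $S^m$, we get
$$H^i(|\Delta|,|\Delta|\setminus\{y\};\kk)\cong H^i(S^m,S^m\setminus\phi^{-1}(y);\kk)\cong H_{m-i}(\phi^{-1}(y);\kk).$$
This is $\kk$ for $i=m$ and zero otherwise. If $y$ is interior to a face $F$, the left-hand side is $\widetilde H^{i-\#F}(\lk_\Delta(F);\kk)$. Hence $\Delta$ is a homology $m$-sphere.
\end{proof}

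We need an algebraic description of $H^{2k}(\overline\Gamma;\ZZ)$. Let $\cH=H^k(\Gamma;\ZZ)$, and let $[\sigma]\in\cH$ be the class of the cochain dual to an oriented $k$-face $\sigma$. For a vertex $v$, let $\cH_v$ be the subgroup generated by the $[\sigma]$ with $v\in\sigma$. Put
$$\cG=(\cH\otimes\cH)/\langle a\otimes b-(-1)^kb\otimes a\rangle,\qquad\cG_0=\sum_v\cH_v\cH_v\subset\cG,$$
where $ab$ denotes the class of $a\otimes b$.

The group $H^{2k}(\Gamma^*;\ZZ)$ is the quotient of $H^{2k}(\Gamma\times\Gamma;\ZZ)=\cH\otimes\cH$ by the classes of the cells outside $\Gamma^*$. Its group of coinvariants under $\ZZ/2$ is $H^{2k}(\overline\Gamma;\ZZ)$, since $2k$ is the top degree. Thus $H^{2k}(\overline\Gamma;\ZZ)=\cG/\cG_0$, and $o(\Gamma)$ is the class of
$$o_f=\sum(f\sigma\cdot f\tau)[\sigma][\tau]\in\cG,$$
where the sum is over unordered pairs of disjoint $k$-faces.

\begin{lemma}\label{resolve}
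Let $k\geq3$, and let $\Gamma$ be the $k$-skeleton of a simplex of dimension at least $k$. There are a $k$-dimensional complex $\Gamma'$ with $o(\Gamma')=0$ and a simplicial surjection $\phi:\Gamma'\to\Gamma$ with $\ZZ[\frac12]$-acyclic fibers.
\end{lemma}

\begin{proof}
We insert a suspended projective plane at each corner of each $k$-face.

\emph{Step 1: a subdivision.} Given a $k$-face $s$ and $v\in s$, a \emph{move at $v$} subdivides $s$ stellarly. It comes with the simplicial map back to the previous complex which sends the new vertex to $v$. The fibers of this map are points and segments.

For each $k$-face $\sigma=\{v_0,\dots,v_k\}$ of $\Gamma$ we perform rounds $i=0,\dots,k$, where round $i$ consists of $k$ moves at $v_i$. Let $v_i'$ be the first new vertex of round $i$. The first move of round $i$ subdivides $\{v_0',\dots,v_{i-1}',v_i,\dots,v_k\}$. Each later move subdivides a $k$-face that contains $v_i$ and all vertices created so far in this round. At the end of the round, $v_i$ and the $k$ new vertices form a $k$-face $s_{v_i,\sigma}$, which later rounds leave alone.

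We obtain a subdivision $\Gamma_1$ of $\Gamma$ and a simplicial surjection $\phi_1:\Gamma_1\to\Gamma$ with $\phi_1(s_{v,\sigma})=\{v\}$. Its fibers are acyclic, by the Vietoris--Begle theorem. The map $\phi_1$ sends each face of $\Gamma$ into itself, so it is homotopic to the identity. Hence $[s]=\pm\phi_1^*[\sigma]$ for each $k$-face $s$ of $\Gamma_1$ lying in $\sigma$.

\emph{Step 2: the complex $\Gamma'$.} Let $s$ be a $k$-simplex. There is a pure $k$-dimensional complex $P$, containing $\partial s$ as an induced subcomplex, such that $|P|$ is obtained from $|\partial s|$ by attaching a $k$-cell by a map of degree $2$. To see this, start with the $6$-vertex projective plane and the boundary of a missing triangle. Then take $k-2$ one-point suspensions, each at a vertex of the missing face.

Let $\Gamma'$ be obtained from $\Gamma_1$ by replacing each $s_{v,\sigma}$ with a copy $P_{v,\sigma}$ of $P$, glued along $\partial s_{v,\sigma}$. Let $\phi_2:\Gamma'\to\Gamma_1$ send the new vertices of $P_{v,\sigma}$ to $v$, and put $\phi=\phi_1\phi_2$. The fibers of $\phi$ and $\phi_1$ differ only over the vertices of $\Gamma$. There, some top-dimensional cells are replaced by cells with twice the boundary, which does not change homology over $\ZZ[\frac12]$. So $\phi$ is a surjection with $\ZZ[\frac12]$-acyclic fibers.

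\emph{Step 3: cohomology.} We use primes for the groups attached to $\Gamma'$. The $k$-faces of $P_{v,\sigma}$ all have the same class $\varepsilon_{v,\sigma}\in\cH'$ up to sign. One of them contains $v$, so $\varepsilon_{v,\sigma}\in\cH'_v$. Since $\phi_2$ maps $P_{v,\sigma}$ to $s_{v,\sigma}$ with degree $\pm2$ relative to $\partial s_{v,\sigma}$, we have
$$\phi^*[\sigma]=\pm2\varepsilon_{v,\sigma}\qquad\text{for all }v\in\sigma.$$
Any other $k$-face $s$ of $\Gamma'$ is a face of $\Gamma_1$ lying in some $\sigma$. It satisfies $\phi(s)\subset\sigma$ and $[s]=\pm\phi^*[\sigma]$. Consequently:
\begin{itemize}
\item[(A)] $\phi^*\cH=2\cH'$, and $\phi^*\cH_v\subset2\cH'_v$ for each vertex $v$ of $\Gamma$.
\item[(B)] If $s$ is a $k$-face of $\Gamma'$ and $v\in\phi(s)$, then $[s]\in\cH'_v$.
\end{itemize}
The group $\cH$ is free, and $\phi^*$ is a rational isomorphism by the Vietoris--Begle theorem. So $2\cH'$ is torsion-free by (A). Thus $\cH'$ is a direct sum of copies of $\ZZ$ and $\ZZ/2$, and then so is $\cG'$. In particular, the torsion of $\cG'$ is annihilated by $2$.

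\emph{Step 4: the obstruction.} Let $f:|\Gamma|\to\RR^{2k}$ be linear on faces and in general position. Let $f'$ be a small generic perturbation of $f\phi$, linear on the faces of $\Gamma'$. Consider disjoint $k$-faces $s,t$ of $\Gamma'$. If $\phi(s)$ meets $\phi(t)$, then $[s][t]\in\cG_0'$ by (B). Suppose that $\phi(s)$ and $\phi(t)$ are disjoint. If one of them has dimension less than $k$, then their images under $f$ are disjoint, so $f's\cdot f't=0$. Otherwise $f's\cdot f't=f\phi(s)\cdot f\phi(t)$, with the induced orientations. Hence
$$o_{f'}\equiv\phi^*o_f\pmod{\cG'_0}.$$
Since $2o(\Gamma)=0$, we have $2o_f\in\cG_0$. By (A), we can write $\phi^*o_f=4x$ with $x\in\cG'$, and $\phi^*(2o_f)=4y$ with $y\in\cG'_0$. Then $4(2x-y)=0$, so $2(2x-y)=0$ by Step 3. Therefore $\phi^*o_f=4x=2y\in\cG'_0$, that is, $o(\Gamma')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
It suffices to treat the $k$-skeleton $\Gamma$ of a simplex, and for this we combine Lemmas \ref{resolve}, \ref{embed} and \ref{collapse}. If the simplex has dimension $2k+2$, then $\Gamma$ violates \eqref{nostress}, so the resulting sphere fails the WLP.
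\end{proof}

We can now determine the fields over which the assumption of Theorem \ref{socle} may be dropped.

\begin{corollary}\label{iff}
For an infinite field $\kk$, the following are equivalent.
\begin{itemize}
\item[(i)] $\chr\kk=2$.
\item[(ii)] Every $\kk$-homology sphere has the WLP.
\item[(iii)] The conclusion of Theorem \ref{socle} holds for every connected $\kk$-homology manifold without boundary.
\end{itemize}
\end{corollary}

\begin{proof}
Lemma \ref{PP} and Theorem \ref{socle} give (i)$\Rightarrow$(ii)$\Rightarrow$(iii). Let $\chr\kk\neq2$. By Theorem \ref{universal}, there is a homology $6$-sphere $L$ containing the $3$-skeleton $\Gamma$ of a simplex with $q$ vertices. The join $\Delta=L*L$ is a homology sphere with $d=14$. We have
$$\dim_\kk\kk[\Gamma*\Gamma]_8\geq\binom q4^2\quad\text{and}\quad\dim_\kk\kk[\Gamma*\Gamma]_7=O(q^7).$$
So, for large $q$, the quotient of $\kk[\Gamma*\Gamma]$ by any $15$ linear forms is nonzero in degree $8$, and the same holds for $\kk[\Delta]$. For a generic Artinian reduction $A$ of $\kk[\Delta]$ and a generic $w$, the map $\times w:A_7\to A_8$ is then not surjective. By Gorenstein duality, $\times w:A_6\to A_7$ is not injective. Hence $\dim_\kk R'_7>g_7(\Delta)=\tilde g_7(\Delta)$, while $\beta_6(\Delta)=0$. So (iii) fails.
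\end{proof}

Our constructions give no control over the face numbers of the spheres they produce. The following problem therefore remains open.

\begin{question}\label{q1}
Let $\chr\kk\neq2$. Is $\tilde g(\Delta)$ non-negative for every connected $\kk$-homology manifold $\Delta$ without boundary? Does Theorem \ref{stacked} hold for all such $\Delta$?
\end{question}

This includes the conjecture of Bagchi and Datta for triangulated manifolds with Betti numbers taken in odd characteristic. It also includes the non-negativity of the $g$-vectors of rational homology spheres. Finally, the restriction $k\geq3$ in Lemma \ref{embed} leaves a question in low dimensions.

\begin{question}
Is there a homology sphere of dimension $4$ or $5$ without the WLP?
\end{question}

\begin{thebibliography}{MNZ}

\bibitem[Ad]{Ad} K. Adiprasito, Combinatorial Lefschetz theorems beyond positivity, arXiv:1812.10454.

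\bibitem[APP]{APP} K. Adiprasito, S. A. Papadakis and V. Petrotou, Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles, arXiv:2101.07245.

\bibitem[AP]{AP} K. Adiprasito and Z. Pat\'akov\'a, A higher-dimensional version of F\'ary's theorem, Bull. Lond. Math. Soc. 57 (2025); arXiv:2404.12265.

\bibitem[AY]{AY} K. Adiprasito and G. Yashfe, The partition complex: an invitation to combinatorial commutative algebra, in: Surveys in Combinatorics 2021, Cambridge Univ. Press, 2021.

\bibitem[AOS]{AOS} G. Avramidi, B. Okun and K. Schreve, Mod $p$ and torsion homology growth in nonpositive curvature, Invent. Math. 226 (2021).

\bibitem[Ba]{Ba} B. Bagchi, The mu vector, Morse inequalities and a generalized lower bound theorem for locally tame combinatorial manifolds, European J. Combin. 51 (2016).

\bibitem[BD]{BD} B. Bagchi and B. Datta, On stellated spheres and a tightness criterion for combinatorial manifolds, European J. Combin. 36 (2014).

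\bibitem[BH]{BH} W. Bruns and J. Herzog, Cohen--Macaulay rings, revised edition, Cambridge Univ. Press, 1998.

\bibitem[FKT]{FKT} M. H. Freedman, V. S. Krushkal and P. Teichner, Van Kampen's embedding obstruction is incomplete for $2$-complexes in $\RR^4$, Math. Res. Lett. 1 (1994).

\bibitem[KX]{KX} K. Karu and E. Xiao, On the anisotropy theorem of Papadakis and Petrotou, Algebr. Comb. 6 (2023), 1313--1330.

\bibitem[Kl]{Kl} V. Klee, A combinatorial analogue of Poincar\'e's duality theorem, Canad. J. Math. 16 (1964).

\bibitem[Mc]{Mc} P. McMullen, The maximum numbers of faces of a convex polytope, Mathematika 17 (1970).

\bibitem[MW]{MW} P. McMullen and D. W. Walkup, A generalized lower-bound conjecture for simplicial polytopes, Mathematika 18 (1971), 264--273.

\bibitem[Me]{Me} S. A. Melikhov, The van Kampen obstruction and its relatives, Proc. Steklov Inst. Math. 266 (2009).

\bibitem[Mu]{Mu} S. Murai, Tight combinatorial manifolds and graded Betti numbers, Collect. Math. 66 (2015).

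\bibitem[MN1]{MN1} S. Murai and E. Nevo, On the generalized lower bound conjecture for polytopes and spheres, Acta Math. 210 (2013).

\bibitem[MN2]{MN2} S. Murai and E. Nevo, On $r$-stacked triangulated manifolds, J. Algebraic Combin. 39 (2014); arXiv:1209.0868.

\bibitem[MNo]{MNo} S. Murai and I. Novik, Face numbers of manifolds with boundary, Int. Math. Res. Not. (2017); arXiv:1509.05115.

\bibitem[MNZ]{MNZ} S. Murai, I. Novik and H. Zheng, Affine stresses, inverse systems, and reconstruction problems, arXiv:2306.09816.

\bibitem[Na]{Na} U. Nagel, Empty simplices of polytopes and graded Betti numbers, Discrete Comput. Geom. 39 (2008).

\bibitem[NS1]{NS1} I. Novik and E. Swartz, Socles of Buchsbaum modules, complexes and posets, Adv. Math. 222 (2009).

\bibitem[NS2]{NS2} I. Novik and E. Swartz, Applications of Klee's Dehn--Sommerville relations, Discrete Comput. Geom. 42 (2009).

\bibitem[PP]{PP} S. A. Papadakis and V. Petrotou, The characteristic $2$ anisotropicity of simplicial spheres, arXiv:2012.09815.

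\bibitem[Wi]{Wi} R. L. Wilder, Monotone mappings of manifolds, Pacific J. Math. 7 (1957).

\end{thebibliography}

\end{document}
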